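\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Supp}{Supp}

\title[Eigenfunctions on rational tori]{Bounds for eigenfunctions on rational tori of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Bourgain's conjecture on the $L^p$ norms of toral eigenfunctions, also called the discrete restriction conjecture for the sphere, in every sufficiently large dimension. The result holds for all eigenvalues, all exponents and all rational tori. On these tori it gives, up to subpolynomial losses, the spectral projector conjecture of Germain and Rydin Myerson for $p\ge \frac{2d}{d-2}$, and the resolvent estimate in the optimal region.
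\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Eigenfunctions and spectral projectors on tori}

\subsubsection{The problem}
Let $Q$ be a positive definite quadratic form in $d\ge3$ variables, and let $\Delta$ be the flat Laplacian on $\T^d=\R^d/\Z^d$ with symbol $-Q(k)$. The torus is \emph{rational} if $Q$ has rational coefficients. Put
$$
p_{ST}=\frac{2(d+1)}{d-1},\qquad p^*=\frac{2d}{d-2},\qquad \sigma(p)=d-1-\frac{2d}{p}.
$$
For the standard torus, Bourgain~\cite{B93} conjectured that if $-\Delta f=\lambda^2f$ and $\lambda\ge1$, then
\begin{equation}\label{conjB}
\|f\|_{L^p}\lesssim_\epsilon \lambda^\epsilon\big(1+\lambda^{\frac{d-2}{2}-\frac dp}\big)\|f\|_{L^2},\qquad 2\le p\le\infty.
\end{equation}
The whole conjecture is equivalent to its critical case $p=p^*$.

Germain and Rydin Myerson~\cite{GRM} placed it in a larger family. Let $P_{\lambda,\delta}$ project onto the frequencies with $|\sqrt{Q(k)}-\lambda|\le\delta$. Their conjecture, with a subpolynomial loss allowed, is that on every flat torus
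\begin{equation}\label{conjG}
\|P_{\lambda,\delta}\|_{L^2\to L^p}\lesssim_\epsilon\lambda^\epsilon\Big((\lambda\delta)^{\frac{d-1}{2}(\frac12-\frac1p)}+\lambda^{\sigma(p)/2}\delta^{1/2}\Big),\qquad \lambda^{-1}\le\delta\le1.
\end{equation}
On a rational torus, the case $\delta=\lambda^{-1}$ is \eqref{conjB}.

\subsubsection{Known results: eigenfunctions}
After the work in~\cite{B93,B13,BD13,BD15a}, the $\ell^2$ decoupling theorem of Bourgain and Demeter~\cite{BD15} gave \eqref{conjB} for $p\le p_{ST}$. Combined with the circle method, it also gave the range $p\ge\frac{2(d-1)}{d-3}$ on the standard torus, for $d\ge4$. Pezzi~\cite{Pezzi} removed the factor $\lambda^\epsilon$ when $d\ge5$ and $p>\frac{2d}{d-4}$. Mudgal~\cite{Mudgal} improved the related additive energy bounds in dimensions three and four. In dimension two, where the question is to avoid the factor $\lambda^\epsilon$, see Xie and Zhang~\cite{XZ}. To our knowledge, \eqref{conjB} was open in every dimension $d\ge3$.

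\subsubsection{Known results: spectral projectors and resolvents}
In~\cite{GRM}, conjecture \eqref{conjG} is proved for $p\le p_{ST}$, and for larger $p$ in part of the region $\delta>\lambda^{-\frac{d-1}{d+1}}$. Further cases in dimensions two and three are due to Demeter and Germain~\cite{DG} and to Germain, Rydin Myerson and Pezzi~\cite{GRMP}.

Dos Santos Ferreira, Kenig and Salo~\cite{DKS} bounded $(\Delta+(x+iy)^2)^{-1}$ from $L^{(p^*)'}$ to $L^{p^*}$, uniformly for $|y|\ge1$, on any compact manifold. On the standard torus, Bourgain, Shao, Sogge and Yao~\cite{BSSY} and then Hickman~\cite{Hickman} enlarged this region, the latter to $|y|\ge x^{-\gamma}$ with $\gamma$ slightly above $\frac13$. The spacing of the eigenvalues rules out $\gamma>1$.

\subsection{Results}

\begin{thm}[Eigenfunctions]\label{thm:main}
There is an absolute constant $d_0$ such that \eqref{conjB} holds on every rational torus of dimension $d\ge d_0$. In particular,
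$$
\boxed{\ \|f\|_{L^{\frac{2d}{d-2}}}\lesssim_{Q,\epsilon}\lambda^\epsilon\|f\|_{L^2}\qquad\text{whenever }-\Delta f=\lambda^2f,\ \lambda\ge1.\ }
$$
\end{thm}

In the following corollaries the torus is rational and $d\ge d_0$.

\begin{cor}[Spectral projectors]\label{cor:proj}
Conjecture \eqref{conjG} holds for all $p\ge p^*$ and all $\lambda^{-1}\le\delta\le1$.
\end{cor}

\begin{cor}[Resolvents]\label{cor:res}
If $x\ge1$ and $x^{-1}\le|y|\le1$, then
$$
\|(\Delta+(x+iy)^2)^{-1}\|_{L^{(p^*)'}\to L^{p^*}}\lesssim_{Q,\epsilon}x^\epsilon.
$$
\end{cor}

\begin{cor}[Additive energy]\label{cor:energy}
For any $A\subset\{k\in\Z^d:Q(k)=\lambda^2\}$ with $\lambda\ge1$, the equation $a_1+a_2=a_3+a_4$ has $\lesssim_{Q,\epsilon}\lambda^\epsilon|A|^{3-\frac2{d-2}}$ solutions in $A$.
\end{cor}

The last exponent is attained by the full lattice sphere. The constant $d_0$ is effective, but it is large and we have not computed it. The proof does not cover small dimensions or irrational tori, and it does not remove the factor $\lambda^\epsilon$. Nor does it give \eqref{conjG} for $p_{ST}<p<p^*$ when $\delta$ is much larger than $\lambda^{-1}$.

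\subsection{The method}
Suppose that a normalized eigenfunction has mass $\mu$ on a set $E$ whose measure is much less than $\mu^{d/2}$. We choose an integer $q$ slightly larger than $1/\mu$, and remember only that the frequencies lie on a sphere modulo $q$. This condition concerns each coset of $q^{-1}\Z^d/\Z^d$ separately. There are then two steps.

\begin{itemize}
\item For a random $q$, most of $E$ meets each coset in at most $q^{d/2}$ points, which are well spread (Section~\ref{sec:modulus}). The reason is that mass on $E$ forces much more mass on the rational translates of $E$. Decoupling is used only here.
\item Such a set of points carries at most a proportion about $1/q$ of the mass on the coset (Theorem~\ref{thm:local}). For $q$ prime to the eigenvalue, Weil's bound gives this for $q^{(d-1)/2}$ points, which corresponds to $p_{ST}$. To reach $q^{d/2}$, we show that a counterexample has additive structure up to a factor $K=q^{O(1)}$, and that structure up to a factor $K$ implies structure up to about $K^{O(1/d)}$. This is an improvement when $d$ is large, and it can be iterated.
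\end{itemize}

Several ingredients have precedents. Averaging over prime moduli is used in discrete restriction by Hu and Li~\cite{HL} and by Bourgain and Demeter~\cite{BD13}. Majorizing a set by congruence conditions is familiar from sieve theory, as in~\cite{GT}. Hickman and Wright~\cite{HW} develop restriction theory modulo an integer, and Pham and Xue~\cite{PX} study restriction to finite field spheres for functions of small support. Bourgain, Dilworth, Ford, Konyagin and Kutzarova~\cite{BDFKK} used additive energy and sum-product estimates to go beyond pointwise bounds for quadratic phases. The principle that the approximate multipliers of a set behave like a ring, which underlies Lemma~\ref{lem:mult}, is from Bourgain, Katz and Tao~\cite{BKT}.

\section{Notation and tools}

After scaling, $Q(k)=k^TMk$ with $M$ an integer symmetric matrix, and $m=\lambda^2$ is an integer. We write $\Pi$ for the Fourier projector onto $\{Q(k)=m\}$, and $\Pi_r$ for the projector onto $\{Q(k)\equiv m \bmod r\}$. The symbol $|A|$ denotes cardinality or Lebesgue measure.

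\subsection{Conventions modulo $q$}\label{sec:conv}
In Sections~\ref{sec:local}--\ref{sec:improve}, $q$ is a product of $s$ distinct primes in $[L,2L]$. The dimension $d$ exceeds a large absolute constant, and $L$ is large in terms of $d$, $s$ and $Q$. In particular $q$ is prime to $2\det M$. Set
$$
R=\Z/q\Z,\qquad N=q^{d/2},\qquad e(t)=e^{2\pi it/q}.
$$
On $R^d$ we use the nondegenerate pairing $x\cdot y=x^TM^{-1}y$, and we put $Q^*(x)=x\cdot x$. On $R^{1+d}$ we use $(x_0,x)\cdot(y_0,y)=x_0y_0+x\cdot y$.

Let $G$ be one of these two groups. For $r\mid q$, let $G[r]=\{x:rx=0\}$. Norms, convolutions and inner products on $G$ use counting measure. We write
$$
\wh\sigma(w)=\sum_x\sigma(x)e(x\cdot w),\qquad \wt\sigma(x)=\overline{\sigma(-x)},\qquad \sigma(Y)=\sum_{x\in Y}\sigma(x).
$$
For $\zeta\in R$, the push-forward of $\sigma$ under multiplication by $\zeta$ is $\zeta_*\sigma$. A Greek letter before a set, as in $\zeta Y$, denotes a dilate. A positive integer, as in $2Y$ or $iY$, denotes an iterated sumset.

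Given a parameter $K\ge L$, the notation $a\preceq b$ means $a\le K^{O(1)}b$, and $a\preceq_kb$ is the same with a parameter $k\ge L$. \emph{In these sections, a constant implied by $O(\cdot)$ without subscripts is absolute. In particular it does not depend on $d$.} When a hypothesis involves $\preceq$, the exponents in the conclusion depend only on those in the hypothesis. Multiplicative constants and powers of $\log L$ are at most $L^{1/d}$, and are absorbed.

\subsection{Quoted results}
We use three facts about finite nonempty subsets $Y,Z$ of an abelian group, with $K\ge2$; see~\cite[Chapters 2 and 6]{TV}.
\begin{itemize}
\item (Pl\"unnecke--Ruzsa) If $|2Y|\le K|Y|$, then $|iY-jY|\le K^{i+j}|Y|$.
\item (Ruzsa covering) $Y$ is covered by at most $|Y+Z|/|Z|$ translates of $Z-Z$.
\item (Balog--Szemer\'edi--Gowers) If $\|\one_Y*\one_Y\|_2^2\ge|Y|^3/K$, then some $Y'\subset Y$ has $|Y'|\ge K^{-O(1)}|Y|$ and $|2Y'|\le K^{O(1)}|Y'|$.
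\end{itemize}
From $\ell^2$ decoupling~\cite{BD15} we need only the bound
\begin{equation}\label{eq:BD}
\|\Pi\|_{L^2\to L^{p_{ST}}}\lesssim_{Q,\epsilon}\lambda^\epsilon.
\end{equation}
For general $Q$, see~\cite[Theorem 1.1 and Section 6.1]{GRM}.

\section{A spectral projector estimate modulo $q$}\label{sec:local}

For $r\mid q$, let $\Pi_r$ also denote the projector of $\ell^2(R^d)$ onto the span of the characters $e(k^Tx)$ with $Q(k)\equiv m\bmod r$.

\begin{defn}
A set $E\subset R^d$ is \emph{sparse} if, for every $r\mid q$, each coset of $R^d[r]$ contains at most $r^{d/2}\min(r,q/r)^{-d/4}$ points of $E$.
\end{defn}

\begin{thm}\label{thm:local}
Under the conventions of Section~\ref{sec:conv}, if $E$ is sparse and $|g|\le\one_E$, then
$$
q\|\Pi_qg\|_2^2\le L^2(\log L)^{O_{d,s}(1)}|E|,
$$
uniformly in $m$.
\end{thm}

Until the end of Section~\ref{sec:improve}, fix a nonempty sparse set $E$, and let $\beta=|E|/N\le1$. Since a residue class modulo $r$ is a coset of $R^d[q/r]$,
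\begin{equation}\label{eq:equi}
|A\bmod r|\ge r^{3d/4}|A|/N\qquad\text{for }A\subset E,\ r\mid q,\ r\le\sqrt q.
\end{equation}

The Ramanujan sum $\sum_{a\in R^\times}e(a(Q(k)-m))$ is the symbol of an operator
\begin{equation}\label{eq:ram}
q\Pi_q+\sum_{r\mid q,\ r\ne q}\pm\, r\Pi_r.
\end{equation}
Complete the square and put $\xi=-(4a)^{-1}$. The resulting Gauss sums have modulus $N$, so the kernel of \eqref{eq:ram} is $N^{-1}T$, where
$$
T=\sum_{\xi\in R^\times}T_\xi,\qquad T_\xi(x,y)=c(\xi)\,e\big(\xi Q^*(x-y)\big),\qquad|c(\xi)|=1.
$$
For $B\subset E$, define
$$
[B]=\sup_{|g|,|g'|\le\one_B}\Big|\sum_{x,y}g(x)g'(y)T(x,y)\Big|.
$$
We call $B$ \emph{heavy} if $[B]>N|E|$.

\begin{prop}\label{prop:partition}
If $s\ge1$, then $E$ can be partitioned into $(\log L)^{O_{d,s}(1)}$ sets $B$ with $[B]\le L^2N|E|$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:local}, given the proposition]
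We use induction on $s$; the case $s=0$ is trivial. For each part $B$, \eqref{eq:ram} gives
$$
q\|\Pi_q(\one_Bg)\|_2^2\le L^2|E|+\sum_{r\mid q,\ r\ne q}r\|\Pi_r(\one_Bg)\|_2^2.
$$
The operator $\Pi_r$ acts separately on the cosets of $R^d[r]\cong(\Z/r\Z)^d$. On each coset it is the projector in the theorem for the modulus $r$, and the trace of $E$ on the coset is sparse for that modulus. So the induction hypothesis bounds the last sum. The triangle inequality over the parts $B$ finishes the proof.
\end{proof}

\section{Sets carrying large Fourier coefficients}

In this section $G$ is $R^d$ or $R^{1+d}$, and $S>0$. The first lemma describes near equality in the uncertainty principle.

\begin{lem}\label{lem:bsg}
Let $\mu\ge0$ and $\sigma$ be functions on $G$ with $\ell^1$ norms at most $1$. Suppose that
$$
\|\mu\|_2^2\preceq S^{-1},\qquad\|\sigma\|_2^2\preceq S/|G|,\qquad\langle|\wh\sigma|,\mu\rangle\succeq1.
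$$
Then some $Y\subset\Supp\mu$ satisfies $\mu(Y)\succeq1$ and $|2Y-2Y|\preceq S$.
\end{lem}

\begin{proof}
Let $\gamma=\langle|\wh\sigma|,\mu\rangle$ and $W_0=\{|\wh\sigma|\ge\gamma/2\}$. Then $\mu(W_0)\ge\gamma/2$, and $|W_0|\preceq S$ by Plancherel's theorem. Let $W$ be the set of $x\in W_0$ with $\mu(x)\ge\gamma/(4|W_0|)$. Then $\mu(W)\ge\gamma/4$, so $|W|\succeq S$ by Cauchy--Schwarz. Choose $\phi$ with $|\phi|=\one_W$ and $\phi\wh\sigma\ge0$. We have
$$
S\preceq\sum\phi\wh\sigma=\sum\wh\phi\,\sigma\le\|\wh\phi\|_4\|\sigma\|_{4/3}\le\big(|G|\,\|\one_W*\one_W\|_2^2\,\|\sigma\|_2^2\big)^{1/4}.
$$
Thus $\|\one_W*\one_W\|_2^2\succeq|W|^3$. The Balog--Szemer\'edi--Gowers and Pl\"unnecke--Ruzsa theorems give $Y\subset W$ with $|Y|\succeq S$ and $|2Y-2Y|\preceq S$. Finally $\mu\succeq1/S$ on $W$, so $\mu(Y)\succeq1$.
\end{proof}

The second lemma compares two functions whose Fourier transforms are large on the same approximate group.

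\begin{lem}\label{lem:transfer}
Let $\mu,\sigma_1,\sigma_2$ be functions on $G$ with $\ell^1$ norms $\preceq1$, and with $\mu,\sigma_2\ge0$. Let $W=\Supp\mu$ and $Y=\Supp\sigma_2$. Suppose that
$$
|W-W|\preceq S,\qquad\|\mu\|_2^2\preceq S^{-1},\qquad\|\sigma_2*\wt\sigma_2\|_2^2\preceq S/|G|,
$$
and that $\langle|\wh\sigma_i|,\mu\rangle\succeq1$ for $i=1,2$. Then $|\sigma_1|(z+2Y-2Y)\succeq1$ for some $z\in G$.
\end{lem}

\begin{proof}
As above, there are sets $W_i\subset W$ with $|W_i|\succeq S$ on which $|\wh\sigma_i|\succeq1$. For some $a$,
$$
|W_1\cap(W_2+a)|\ge|W_1||W_2|/|W-W|\succeq S.
$$
Let $\tau=\sigma_2*\wt\sigma_2*\sigma_2*\wt\sigma_2$. Expanding and taking absolute values gives
$$
S\preceq\sum_x|\wh\sigma_1(x)|^2|\wh\sigma_2(x-a)|^4\le|G|\,\big\langle|\sigma_1|*|\wt\sigma_1|,\tau\big\rangle.
$$
The function $\tau$ is supported on $2Y-2Y$, and $\tau\le\|\sigma_2*\wt\sigma_2\|_2^2\preceq S/|G|$. Hence $(|\sigma_1|*|\wt\sigma_1|)(2Y-2Y)\succeq1$, and the claim follows by averaging.
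\end{proof}

\section{Pieces and their resonances}\label{sec:pieces}

We would like to show that only a few terms $T_\xi$ contribute to $[B]$. However, the relevant $\xi$ may depend on the points. For instance, consider rational vectors $x=u/j$ and $y=u'/j'$ with $j\mid|u|^2$ and $j'\mid|u'|^2$. Then $jj'|x-y|^2$ is an integer. This suggests allowing $\xi$ to be a product $b(x)b'(y)$.

\subsection{Scaled sets}
A \emph{scaled set} is a nonempty set $A\subset E$ together with
\begin{itemize}
\item a function $b:A\to R^\times$, the \emph{scaling}, whose level sets are called \emph{fibres};
\item an equivalence relation $\sim$ on $A$, each of whose \emph{classes} lies in a fibre;
\item a power of two $J\in[1,N]$, the \emph{parameter}.
\end{itemize}
For $x\sim x'$, with $b=b(x)=b(x')$, put
$$
X(x)=b\,(1,x),\quad V(x,x')=b\,(x-x'),\quad U(x,x')=b\,\big(Q^*(x)-Q^*(x'),-2(x-x')\big).
$$
Define functions $\nu,\omega$ on $R^{1+d}$ and $\pi$ on $R^d$ by
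$$
\nu=\frac1N\sum_{x\in A}\one_{\{X(x)\}},\qquad
\omega=\frac J{N^2}\sum_{x\sim x'}\one_{\{U(x,x')\}},\qquad
\pi=\frac J{N^2}\sum_{x\sim x'}\one_{\{V(x,x')\}}.
$$
We also use the symmetric sets
$$
\cH=X(A)-X(A),\qquad\cU=\Supp\omega,\qquad\cV_i=\{v:(0,v)\in i\cH\}.
$$
Objects attached to a second scaled set $A'$ carry a prime.

Let $\pi^*$ and $\omega^*$ be the functions obtained when the classes are replaced by the whole fibres. Then $\pi\le\pi^*$ and $\Supp\pi^*\subset\cV_1$. Summing over the classes $C$, we have
$$
\wh\pi(u)=\frac J{N^2}\sum_C\Big|\sum_{x\in C}e(b(x)\,x\cdot u)\Big|^2,
$$
and $\wh\omega$ is a similar sum of squares.

Suppose that there are at most $KJ$ classes, and at most $K$ in each fibre. Then Cauchy--Schwarz gives
\begin{equation}\label{eq:star}
0\le\wh{\pi^*}\le K\wh\pi,\qquad0\le\wh{\omega^*}\le K\wh\omega,\qquad|\wh\nu(u_0,u)|^2\le K\wh\pi(u).
\end{equation}
Also $\sum_{u_0}|\wh\nu(u_0,u)|^2=qJ^{-1}\wh{\pi^*}(u)$. By Plancherel's theorem it follows that
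\begin{equation}\label{eq:nuenergy}
\|\nu*\wt\nu\|_2^2\le K^2J^{-1}\|\pi\|_2^2.
\end{equation}

For two scaled sets $A,A'$, a unit $\xi$, and functions $|g|\le\one_A$, $|g'|\le\one_{A'}$, let
$$
\Lambda_\xi(g,g')=\sum_{x,y}g(x)g'(y)T_{\xi b(x)b'(y)}(x,y),\qquad
\rho_\xi(A,A')=\sup_{g,g'}\frac{|\Lambda_\xi(g,g')|}{|A||A'|}\le1.
$$
Whatever the scalings are, $\sum_\xi\Lambda_\xi(g,g')=\sum_{x,y}g(x)g'(y)T(x,y)$. We think of $\xi$ as a resonance when $\rho_\xi$ is large.

For $x\sim x'$ we have the identity
$$
b(x)b'(y)\big(Q^*(x-y)-Q^*(x'-y)\big)=U(x,x')\cdot X'(y).
$$
Apply Cauchy--Schwarz in $y$ and in the class of $x$. The factor $c(\xi b(x)b'(y))$ disappears, and if $A$ has at most $KJ$ classes we obtain
\begin{equation}\label{eq:CS}
\big(N^{-2}|\Lambda_\xi(g,g')|\big)^2\le K\sum_u\omega(u)\,|\wh{\nu'}(\xi u)|.
\end{equation}
The same holds with $A$ and $A'$ exchanged.

\subsection{Pieces}

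\begin{defn}
Let $D\in[1,N]$ be a power of two. A scaled set is a \emph{$K$-piece with defect $D$} if
\begin{enumerate}
\item[(P1)] $|A|\ge N/K$, there are at most $KJ$ classes, and each fibre contains at most $KN/J$ points and at most $K$ classes;
\item[(P2)] $\|\pi\|_2^2\le K/(DN)$ and $\|\omega\|_2^2\le KJ/(qN)$;
\item[(P3)] $|2\cH|\le KDJN$ and $|2\cU|\le KqN/J$.
\end{enumerate}
When no defect is mentioned, $D=1$. A $K$-piece is \emph{balanced} if
$$
|\cH\bmod(q/r)|\ge K^{-1}JN\,r^{-d/2-1}\qquad\text{for all }r\mid q.
$$
Two pieces are \emph{similar} if $J=J'$ and if, for each $r\mid q$, the numbers $|\cV_2\cap R^d[r]|$ and $|\cV'_2\cap R^d[r]|$ lie in the same dyadic interval.
\end{defn}

These properties survive increasing $K$, and multiplying a scaling by a unit. A $K$-piece with defect $D$ is a $KD$-piece.

By (P1), the total masses of $\nu,\pi,\omega,\pi^*,\omega^*$ lie between $K^{-O(1)}$ and $K$. So if $A$ and $A'$ satisfy (P1), then \eqref{eq:CS}, Cauchy--Schwarz and \eqref{eq:star} give
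\begin{equation}\label{eq:res}
\rho_\xi(A,A')^4\preceq\sum_u\omega(u)|\wh{\nu'}(\xi u)|^2\preceq\sum_v\pi(v)\wh{\pi'}(2\xi v).
\end{equation}

For a $K$-piece and $i\le100$ we have
\begin{equation}\label{eq:sizes}
\begin{gathered}
\|\nu*\wt\nu\|_2^2\preceq\frac1{JN},\qquad\|\pi^*\|_2^2\preceq\frac1N,\\
|i\cH|\preceq JN,\qquad|i\cU|\preceq\frac{qN}J,\qquad|\cV_i|\preceq N.
\end{gathered}
\end{equation}
The first two bounds follow from \eqref{eq:nuenergy} and \eqref{eq:star}. Cauchy--Schwarz then gives $|\cH|\succeq JN$ and $|\cU|\succeq qN/J$, so the next two follow from the Pl\"unnecke--Ruzsa inequality. For the last, $b$ takes $\succeq J$ values, whence $J|\cV_i|\preceq|X(A)+i\cH|\preceq JN$. Note that $JN\cdot qN/J=|R^{1+d}|$, so $\cH$ and $\cU$ have the sizes of dual subgroups.

We record a covering property of $K$-pieces $A,A'$. For $\zeta\in R$,
\begin{equation}\label{eq:cover}
\parbox{0.82\textwidth}{if a translate of $i\cH'$ contains $\zeta X(x)$ for $\succeq N$ points $x\in A$, then $\zeta\cH$ is covered by $\preceq1$ translates of $(4i)\cH'$.}
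\end{equation}
Indeed, let $B$ be the set of these points and $Y=X(B)-X(B)$. The first bound in \eqref{eq:sizes} gives $|Y|\succeq JN\succeq|\cH+Y|$. So $\cH$ is covered by $\preceq1$ translates of $Y-Y$.

\subsection{Counting multipliers}
Call $\zeta\in R$ a \emph{$K$-multiplier} from $A$ to $A'$ if some translate of $5\cH'$ contains $\zeta X(x)$ for at least $N/K$ points $x\in A$. The next lemma is the source of the exponent $1/d$.

\begin{lem}\label{lem:mult}
Let $A,A'$ be balanced $K$-pieces with the same parameter. There are at most $LK^{O(1/d)}$ $K$-multipliers from $A$ to $A'$.
\end{lem}

\begin{proof}
Let $\zeta,\zeta'$ be two of them, and let $r\mid q$ be the additive order of $\zeta-\zeta'$. By \eqref{eq:cover}, the set $(\zeta-\zeta')\cH$ is covered by $\preceq1$ translates of $40\cH'$. It has $|\cH\bmod r|$ elements, all of which vanish modulo $q/r$. Therefore
$$
|\cH\bmod r|\;|\cH'\bmod(q/r)|\le|(\zeta-\zeta')\cH+\cH'|\preceq JN.
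$$
Let $r_1=\min(r,q/r)$. On the left, the factor with modulus $r_1$ is $\succeq r_1^{3d/4}$ by \eqref{eq:equi}, because $X(x)\bmod r_1$ determines $x\bmod r_1$. The other factor is $\succeq JNr_1^{-d/2-1}$, because the pieces are balanced. So $r_1^{d/4-1}\preceq1$. In other words $r_1\le K_1$, where $K_1=K^{O(1/d)}$.

If $q\le K_1$ there is nothing to prove. Otherwise $q$ has a divisor $r_0$ with $K_1<r_0\le2LK_1$. If $\zeta\equiv\zeta'\bmod r_0$, then $q/r\ge r_0>K_1$, so $r\le K_1$. At most $K_1^2$ elements of $R$ have order at most $K_1$. Hence there are at most $r_0K_1^2$ multipliers.
\end{proof}

We shall combine this with a dyadic summation, which is valid since $d$ is large. For numbers $\tau_\zeta\in[0,1]$,
\begin{equation}\label{eq:dyadic}
\parbox{0.82\textwidth}{if $|\{\zeta:\tau_\zeta\ge1/K'\}|\le L(K')^{O(1/d)}$ for every $K'\ge K$, then $\sum_\zeta\tau_\zeta^{1/2}\le LK^{O(1/d)}$.}
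\end{equation}
Our hypotheses always survive increasing $K$, so it is enough to check the assumption of \eqref{eq:dyadic} with $K'=K$.

\subsection{Counting resonances}

\begin{lem}\label{lem:balanced}
If $A,A'$ are similar $K$-pieces and $\rho_\xi(A,A')\succeq1$ for some $\xi$, then both are balanced $K^{O(1)}$-pieces.
\end{lem}

\begin{proof}
Fix $r\mid q$, and let $F=\cV_2\cap R^d[r]$ and $F'=\cV'_2\cap R^d[r]$. By \eqref{eq:res},
$$
1\preceq\frac1{|F||F'|}\sum_{a,a'\in R^d}\Big|\sum_{v\in a+F}\ \sum_{v'\in a'+F'}\pi(v)\pi'(v')e(2\xi v\cdot v')\Big|.
$$
As $q$ is squarefree, the pairing is nondegenerate on $R^d[r]$. By Plancherel's theorem on that group, the inner sum has modulus at most $r^{d/2}\|\pi\|_{\ell^2(a+F)}\|\pi'\|_{\ell^2(a'+F')}$. Only $a\in\cV_3$ contribute, so
$$
\sum_a\|\pi\|_{\ell^2(a+F)}\le|\cV_3|^{1/2}|F|^{1/2}\|\pi\|_2\preceq|F|^{1/2},
$$
and likewise for $\pi'$. Thus $|F||F'|\preceq r^d$. By similarity, $|F|$ and $|F'|$ are both $\preceq r^{d/2}$.

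A residue class modulo $q/r$ allows $r$ values of the first coordinate. For each value, it contains at most $|F|$ elements of $\cH$. Since $|\cH|\succeq JN$, the piece $A$ is balanced, and so is $A'$.
\end{proof}

\begin{lem}\label{lem:count}
Let $A,A'$ be $K$-pieces with the same parameter. Suppose that they are similar, or that $A$ is balanced. Then
$$
|\{\xi:\rho_\xi(A,A')\ge1/K\}|+\sum_\xi\rho_\xi(A,A')^{1/2}\le LK^{O(1/d)}.
$$
\end{lem}

\begin{proof}
By \eqref{eq:dyadic} it suffices to bound the first term. Suppose that $\rho_{\xi_0}\ge1/K$ and $\rho_\xi\ge1/K$. In either case $A$ is a balanced $K^{O(1)}$-piece, by Lemma~\ref{lem:balanced}. Apply Lemma~\ref{lem:transfer} with
$$
\mu=\omega',\qquad\sigma_1=\xi_*\nu,\qquad\sigma_2=(\xi_0)_*\nu,\qquad S=qN/J.
$$
Its hypotheses follow from (P2), \eqref{eq:res} and \eqref{eq:sizes}. It shows that $\xi/\xi_0$ is a $K^{O(1)}$-multiplier from $A$ to $A$. Now use Lemma~\ref{lem:mult}.
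\end{proof}

\section{Improving the pieces}\label{sec:improve}

\subsection{A strong resonance gives a better piece}
The next lemma shows that a strong resonance forces (P2), with a constant much better than $K$. Here it is essential that the phase of $T_\xi$ contains the quadratic term $Q^*(x)$.

\begin{lem}\label{lem:energy}
Let $A,A'$ be balanced $K$-pieces with the same parameter $J_0$, and with $\rho_1(A,A')\succeq1$. Let $k\ge LK^{1/d}$. Let $B\subset A$ and $B'\subset A'$ meet each fibre in at most $N/J$ and $N/J'$ points respectively, where $J\preceq J_0$. Suppose that some $|g'|\le\one_{B'}$ satisfies
$$
\Big|\sum_yg'(y)T_{b(x)b'(y)}(x,y)\Big|\succeq_kN\qquad\text{for every }x\in B.
$$
Regard $B$ as a scaled set with scaling $b$ and parameter $J$, whose classes are its fibres. Then
$$
\|\omega_B\|_2^2\preceq_k\frac J{qN},\qquad\|\pi_B\|_2^2\preceq_k\frac J{J'N}.
$$
\end{lem}

\begin{proof}
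The functions $\nu_B,\omega_B,\pi_B$ have mass at most $1$. Moreover $\omega_B\preceq\omega^*$ and $\pi_B\preceq\pi^*$ pointwise.

\subsubsection*{Step 1: the bound for $\omega_B$}
If $U(x,x')=(u_0,u)$, then $x'=x+u/(2b(x))$ is determined by $x$. Substituting this into the first coordinate gives
$$
(u_0,u)\cdot X(x)=-Q^*(u)/4.
$$
Detecting this equation by characters, we get $\omega_B(w)\le\frac J{qN}\sum_{\zeta\in R}|\wh{\nu_B}(\zeta w)|$ for all $w\in R^{1+d}$. Hence
$$
\|\omega_B\|_2^2\le\frac J{qN}\sum_\zeta\tau_\zeta,\qquad\tau_\zeta=\big\langle|\wh{\zeta_*\nu_B}|,\omega_B\big\rangle\le1.
$$
Suppose that $\tau_\zeta\ge1/K$, and let $\sigma_1=\zeta_*\nu_B\ge0$. By \eqref{eq:star},
$$
1\preceq\langle|\wh\sigma_1|^2,\omega^*\rangle=\langle\sigma_1*\wt\sigma_1,\wh{\omega^*}\rangle\le K\langle\sigma_1*\wt\sigma_1,\wh\omega\rangle=K\langle|\wh\sigma_1|^2,\omega\rangle.
$$
Also $\langle|\wh{\nu'}|,\omega\rangle\succeq1$ by \eqref{eq:res}. Lemma~\ref{lem:transfer}, with $\mu=\omega$, $\sigma_2=\nu'$ and $S=qN/J_0$, shows that $\zeta$ is a $K^{O(1)}$-multiplier from $A$ to $A'$. By Lemma~\ref{lem:mult} and \eqref{eq:dyadic}, $\sum\tau_\zeta\le LK^{O(1/d)}\preceq_k1$.

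\subsubsection*{Step 2: the bound for $\pi_B$}
For $a\in R^\times$ and $w\in R^d$, let
$$
\Phi(a,w)=\frac1N\sum_yg'(y)T_{ab'(y)}(w/a,y).
$$
By hypothesis $|\Phi|\succeq_k1$ on $X(B)$. Now $\pi_B(v)$ is $JN^{-2}$ times the number of $x\in B$ with $X(x)+(0,v)\in X(B)$. Therefore
\begin{equation}\label{eq:pibound}
\|\pi_B\|_2^2\preceq_k\frac J{N^2}\sum_{x\in B}\sum_v\pi_B(v)\,|\Phi(X(x)+(0,v))|^2.
\end{equation}
In the $y$ term of $\Phi(a,w)$, the only dependence on $w$ is through the phase
$$
a^{-1}b'(y)Q^*(w)-2b'(y)\,y\cdot w.
$$
Expand the square in \eqref{eq:pibound} as a sum over $y_1,y_2\in B'$. For each triple $(x,y_1,y_2)$ there are unique $\zeta\in R$ and $z\in R^d$ with
\begin{equation}\label{eq:triple}
\zeta X(x)-X'(y_1)+X'(y_2)=(0,z).
\end{equation}
The corresponding term depends on $v$ only through $e(\zeta Q^*(v)+2v\cdot z)$.

Let $\kappa_\zeta(z)$ be $J'N^{-3}$ times the number of triples satisfying \eqref{eq:triple}. For fixed $\zeta$, $x$ and $y_1$, the fibre of $y_2$ is determined. So each $x\in B$ contributes mass at most $1/N$ to $\kappa_\zeta$. We obtain
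$$
\|\pi_B\|_2^2\preceq_k\frac J{J'N}\sum_\zeta\tau'_\zeta,\qquad
\tau'_\zeta=\sum_z\kappa_\zeta(z)\Big|\sum_v\pi_B(v)e(\zeta Q^*(v)+2v\cdot z)\Big|\le1.
$$
Suppose that $\tau'_\zeta\ge1/K$. Choosing phases and exchanging the sums, we find $\sigma_1$ with $|\sigma_1|=\kappa_\zeta$ and $\sum_v\pi^*(v)|\wh\sigma_1(2v)|\succeq1$. By \eqref{eq:res}, also $\sum_v\pi^*(v)\wh{\pi'}(2v)\succeq1$.

Apply Lemma~\ref{lem:transfer} on $R^d$, with $\mu=2_*\pi^*$, $\sigma_2=\pi'$ and $S=N$. It gives $\kappa_\zeta(z_0+\cV'_4)\succeq1$ for some $z_0$. By \eqref{eq:triple}, $\zeta X(x)\in(0,z_0)+5\cH'$ for $\succeq N$ points $x$. So $\zeta$ is again a $K^{O(1)}$-multiplier, and $\sum\tau'_\zeta\preceq_k1$ as before.
\end{proof}

\begin{prop}\label{prop:sharpen}
Let $A,A'$ be balanced $K$-pieces with the same parameter $J_0$, and let $LK^{1/d}\le k\preceq1$. Suppose that $|g|\le\one_A$, $|g'|\le\one_{A'}$ and $|\Lambda_1(g,g')|\succeq_kN^2$. Then $\Supp g$ or $\Supp g'$ contains a $k^{O(1)}$-piece with some defect.
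\end{prop}

\begin{proof}
Sort the points of $\Supp g$ dyadically, by the number of points of $\Supp g$ in their fibre, and do the same for $g'$. This gives $B_0\subset\Supp g$, $B'_0\subset\Supp g'$ and powers of two $J,J'\in[1,N]$ such that
$$
|\Lambda_1(\one_{B_0}g,\one_{B'_0}g')|\succeq_kN^2,
$$
and such that the nonempty fibres of $B_0$ and $B'_0$ have sizes in $(\frac N{2J},\frac NJ]$ and $(\frac N{2J'},\frac N{J'}]$. By symmetry we may assume $J\le J'$. From $N\preceq|B_0|\le KJ_0N/J$ we get $J\preceq J_0$, and likewise $J'\preceq J_0$.

Subsets of $B_0$ and $B'_0$ will be regarded as scaled sets with parameters $J$ and $J'$, whose classes are their fibres. They have at most $2J$ and $2J'$ classes. So \eqref{eq:nuenergy} and \eqref{eq:CS} hold for them with $2$ in place of $K$.

Discard the points $y$ at which the inner sum over $x$ is small, and then the points $x$ at which the new inner sum over $y$ is small. This gives $B'_1\subset B'_0$ and $B_1\subset B_0$, both of size $\succeq_kN$, such that
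\begin{align}
\Big|\sum_{x\in B_0}g(x)T_{b(x)b'(y)}(x,y)\Big|&\succeq_kN\qquad(y\in B'_1),\notag\\
\Big|\sum_{y\in B'_1}g'(y)T_{b(x)b'(y)}(x,y)\Big|&\succeq_kN\qquad(x\in B_1).\label{eq:pointwise}
\end{align}
Apply Lemma~\ref{lem:energy} to $(B_1,B'_1)$ and to $(B'_1,B_0)$, and use \eqref{eq:nuenergy}. We obtain
\begin{equation}\label{eq:newenergy}
\begin{gathered}
\|\omega_{B_1}\|_2^2\preceq_k\frac J{qN},\qquad\|\pi_{B_1}\|_2^2\preceq_k\frac J{J'N},\qquad\|\nu_{B_1}*\wt\nu_{B_1}\|_2^2\preceq_k\frac1{J'N},\\
\|\omega_{B'_1}\|_2^2\preceq_k\frac{J'}{qN},\qquad\|\nu_{B'_1}*\wt\nu_{B'_1}\|_2^2\preceq_k\frac1{JN}.
\end{gathered}
\end{equation}

It remains to arrange (P3). By \eqref{eq:pointwise} and \eqref{eq:CS},
$$
\langle\wh{\omega_{B'_1}},\nu_{B_1}*\wt\nu_{B_1}\rangle=\langle|\wh{\nu_{B_1}}|^2,\omega_{B'_1}\rangle\succeq_k1.
$$
Apply Lemma~\ref{lem:bsg}, with $k$ in place of $K$, to $\mu=\nu_{B_1}*\wt\nu_{B_1}$, $\sigma=\omega_{B'_1}$ and $S=J'N$. We get a set $Y$ with $|2Y-2Y|\preceq_kJ'N$. By averaging, a translate of $Y$ contains $X(B_2)$ for some $B_2\subset B_1$ of size $\succeq_kN$.

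Since \eqref{eq:pointwise} holds on $B_2$, \eqref{eq:CS} gives $\langle|\wh{\nu_{B'_1}}|^2,\omega_{B_2}\rangle\succeq_k1$. Apply Lemma~\ref{lem:bsg} again, to $\mu=\omega_{B_2}$, $\sigma=\nu_{B'_1}*\wt\nu_{B'_1}$ and $S=qN/J$. We get a set $Y'$ with $\omega_{B_2}(Y')\succeq_k1$ and $|2Y'-2Y'|\preceq_kqN/J$.

In each fibre of $B_2$, choose the point $x_0$ for which $U(x,x_0)\in Y'$ has the most solutions $x$, and keep those solutions. Let $B_3$ be the set of points kept. There are $\succeq_kN^2/J$ pairs with $U(x,x')\in Y'$, and each fibre has at most $N/J$ points. So $|B_3|\succeq_kN$. On $B_3$ we have
$$
U(x,x')=U(x,x_0)-U(x',x_0)\in Y'-Y'.
$$
The bounds \eqref{eq:newenergy} pass to subsets. Hence $B_3$ is a $k^{O(1)}$-piece with parameter $J$ and defect $J'/J$.
\end{proof}

\subsection{A heavy set has a strong resonance}
Call $B\subset E$ \emph{$K$-structured} if it lies in a union of disjoint, pairwise similar $K$-pieces with a common defect.

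\begin{prop}\label{prop:step}
There is an absolute constant $C_0\ge10$ with the following property. If $K\ge L^{10}$, and $B$ is heavy and $K$-structured, then
\begin{enumerate}
\item $[B]\le LK^{C_0/d}|E|^2$;
\item $B$ contains a $(LK^{1/d}/\beta)^{C_0}$-piece with some defect.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A_i$ be the pieces, with scalings $b_i$, parameter $J$ and defect $D$. By (P1) there are at most $K$ of them, and $\beta\ge1/K$.

\subsubsection*{Step 1: the defect is small}
By \eqref{eq:res}, Plancherel's theorem and (P2),
$$
\rho_\xi(A_i,A_j)^4\preceq N\|\pi_i\|_2\|\pi_j\|_2\preceq D^{-1}.
$$
Lemma~\ref{lem:count}, with $KD$ in place of $K$, now gives
$$
|E|^2<[B]\le\sum_{i,j}|A_i||A_j|\sum_\xi\rho_\xi(A_i,A_j)\preceq D^{O(1/d)-1/8}|E|^2.
$$
Thus $D\preceq1$, and the $A_i$ are $K^{O(1)}$-pieces. Let $\Xi_{ij}=\{\xi:\rho_\xi(A_i,A_j)\ge1/K\}$. By Lemma~\ref{lem:count} again, there is $k_0=LK^{O(1/d)}$ with
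$$
|\Xi_{ij}|\le k_0,\qquad\sum_\xi\rho_\xi(A_i,A_j)^{1/2}\le k_0.
$$
This proves (1).

\subsubsection*{Step 2: choosing reference points}
For $x\in B\cap A_i$ and $y\in B\cap A_j$, put
$$
T^\sharp(x,y)=\sum_{\xi\in\Xi_{ij}}T_{\xi b_i(x)b_j(y)}(x,y),
$$
and let $T^\sharp=0$ elsewhere. Then $|T^\sharp|\le k_0$. Since $K\ge L^{10}$ and $d$ is large, all $|g|,|g'|\le\one_B$ satisfy
\begin{equation}\label{eq:tail}
\Big|\sum_{x,y}g(x)g'(y)(T-T^\sharp)(x,y)\Big|\le k_0K^{-1/2}|E|^2\le\frac{|E|^2}{32k_0^3}.
\end{equation}
As $B$ is heavy, for some such $g,g'$ the average of $g(x)g'(y)T^\sharp(x,y)$ over $E^2$ has modulus at least $\frac12$. Two applications of Cauchy--Schwarz give
$$
\frac1{|E|^4}\sum_{x,y,x_1,y_1}T^\sharp(x,y)\overline{T^\sharp(x,y_1)}\;\overline{T^\sharp(x_1,y)}\,T^\sharp(x_1,y_1)\ge\frac1{16}.
$$
Fix suitable $x_1,y_1\in B$, and let $g_1=\overline{T^\sharp(\cdot,y_1)}/k_0$ and $g_2=\overline{T^\sharp(x_1,\cdot)}/k_0$. Then $|g_1|,|g_2|\le\one_B$, and by \eqref{eq:tail},
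\begin{equation}\label{eq:large}
\Big|\sum_{x,y}g_1(x)g_2(y)T(x,y)\Big|\ge\frac{|E|^2}{32k_0^3}.
\end{equation}

\subsubsection*{Step 3: merging pieces}
Let $A^\circ=A_l$ be the piece containing $y_1$, with its present scaling, and let $I=\{i:\Xi_{il}\ne\emptyset\}$. For each $i\in I$, multiply the scaling of $A_i$ by an element of $\Xi_{il}$. Then $\rho_1(A_i,A^\circ)\ge1/K$.

Let $A$ be the union of these rescaled pieces, with parameter $J$ and with their classes as its classes. It contains $\Supp g_1$. We claim that $A$ is a balanced $K^{O(1)}$-piece.

Conditions (P1) and (P2) hold because $|I|\le K$, $\pi=\sum\pi_i$ and $\omega=\sum\omega_i$. Fix $j\in I$. By Lemma~\ref{lem:balanced}, $A_j$ is balanced. Since $\cH\supset\cH_j$, so is $A$. For (P3), note that \eqref{eq:res} gives, for every $i\in I$,
$$
\langle|\wh\nu_i|,\omega^\circ\rangle\succeq1,\qquad\langle\wh\omega_i,\nu^\circ*\wt{\nu^\circ}\rangle=\langle|\wh{\nu^\circ}|^2,\omega_i\rangle\succeq1.
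$$

First apply Lemma~\ref{lem:transfer} with $\mu=\omega^\circ$, $\sigma_1=\nu_i$, $\sigma_2=\nu_j$ and $S=qN/J$. A translate of $2\cH_j$ then contains $\succeq N$ points of $X(A_i)$. By \eqref{eq:cover}, $X(A_i)$ is covered by $\preceq1$ translates of $8\cH_j$.

Next apply the lemma with $\mu=\nu^\circ*\wt{\nu^\circ}$, $\sigma_1=\omega_i$, $\sigma_2=\omega_j$ and $S=JN$. Some set $Y=\cU_i\cap(z+4\cU_j)$ then has $\omega_i(Y)\succeq1$. By (P2) and (P3), $|Y|\succeq qN/J\succeq|\cU_i+Y|$. By Ruzsa covering, $\cU_i$ is covered by $\preceq1$ translates of $8\cU_j$.

Taking unions over $i\in I$, we get $|2\cH|\preceq|32\cH_j|\preceq JN$ and $|2\cU|\preceq|16\cU_j|\preceq qN/J$. This proves the claim. In the same way, starting again from the original scalings and using $x_1$, we find a balanced $K^{O(1)}$-piece $A'\supset\Supp g_2$ with parameter $J$.

\subsubsection*{Step 4: conclusion}
For the pair $(A,A')$, the sum in \eqref{eq:large} equals $\sum_\xi\Lambda_\xi(g_1,g_2)$. Lemma~\ref{lem:count} gives
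$$
\sum_\xi|\Lambda_\xi(g_1,g_2)|^{1/2}\le LK^{O(1/d)}|E|.
$$
So for some $\xi$,
$$
|\Lambda_\xi(g_1,g_2)|\ge(LK^{1/d})^{-O(1)}|E|^2\ge(LK^{1/d}/\beta)^{-O(1)}N^2.
$$
Absorb $\xi$ into the scaling of $A$. Then apply Proposition~\ref{prop:sharpen}, with $K^{O(1)}$ in place of $K$ and with $k$ a suitable absolute power of $LK^{1/d}/\beta$. This proves (2).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:partition}}
We first show that every heavy set $B$ contains a $q^{O(1)}$-piece. Since $N|E|<[B]\le q|E|^2$, we have $\beta>1/q$. So there are a unit $\xi$ and functions $|g|,|g'|\le\one_B$ with
$$
\Big|\sum_{x,y}g(x)g'(y)e(-2\xi x\cdot y)\Big|\ge N^2/q^2.
$$
Apply Lemma~\ref{lem:bsg} with $K=q$, $S=N$, $\mu=\one_B/N$ and $\sigma=(-2\xi)_*g'/N$. It gives $Y\subset B$ with $|Y|\ge q^{-O(1)}N$ and $|2Y-2Y|\le q^{O(1)}N$. Give $Y$ the scaling $b=1$, a single class, and $J=1$. Then $\|\omega\|_2^2\le\|\pi\|_2^2\le1/N$ and $|2\cU|\le q|2Y-2Y|$. So $Y$ is a $q^{O(1)}$-piece.

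Now suppose that every heavy subset of a set $B$ contains a $K$-piece with some defect. Remove such pieces from $B$ until what is left is not heavy. Sort the removed pieces by their parameter, their defect, and the dyadic sizes of the $2^s$ sets $\cV_2\cap R^d[r]$. This partitions $B$ into one set which is not heavy and $(\log L)^{O_{d,s}(1)}$ sets which are $K$-structured.

Apply this first to $E$, with $K=q^{O(1)}\ge L^{10}$. Let $K_*=(L/\beta)^{4C_0}$, and assume that $d\ge4C_0^2$. If $K>K_*$, then
$$
(LK^{1/d}/\beta)^{C_0}\le K^{1/2}\qquad\text{and}\qquad K^{1/2}\ge L^{10}.
$$
Subsets of $K$-structured sets are $K$-structured. So by Proposition~\ref{prop:step}(2), we can repeat the procedure on each $K$-structured part, with $K^{1/2}$ in place of $K$.

After $O_s(1)$ rounds we have $K\le K_*$, and $E$ is partitioned into $(\log L)^{O_{d,s}(1)}$ sets. Those which are not heavy satisfy the required bound. For the others, Proposition~\ref{prop:step}(1) gives
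$$
[B]\le L(L/\beta)^{4C_0^2/d}|E|^2\le L^2N|E|.
$$
This proves Proposition~\ref{prop:partition}, and with it Theorem~\ref{thm:local}. \qed

\section{Finding a good modulus}\label{sec:modulus}

We return to the torus. Let $\Gamma=\|\Pi\|_{L^2\to L^{p^*}}^2$. Suppose, for a contradiction, that for some fixed $\eta>0$ we have $\Gamma\ge\lambda^\eta$ along a sequence $\lambda\to\infty$. Put $L=\lambda^{\eta/100}$. From now on constants may depend on $d$, $Q$ and $\eta$, and $a\lessapprox b$ means $a\le\lambda^{o(1)}b$.

\subsection{An extremal level set}
Let $f=\Pi f$ satisfy $\|f\|_{L^2}=1$ and $\|f\|_{L^{p^*}}^2=\Gamma$. Cut $\T^d$ into cubes of side $1/\lceil\lambda^d\rceil$. Since $\|f\|_{L^\infty}\lesssim\lambda^{d/2}$ and $\|\nabla f\|_{L^\infty}\lesssim\lambda^{d/2+1}$, the function $f$ varies by $o(1)$ on each cube. By dyadic pigeonholing, there are $\alpha\ge1$ and a union of cubes $E$, on which $|f|\sim\alpha$, such that $\alpha^{p^*}|E|\gtrapprox\Gamma^{p^*/2}$. Thus
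\begin{equation}\label{eq:mu}
\mu:=\int_E|f|^2\sim\alpha^2|E|\gtrapprox\Gamma|E|^{2/d}.
\end{equation}
Choose the integer $s$ with
\begin{equation}\label{eq:s}
L^{10}\le L^s\mu<L^{11}.
\end{equation}
As $\lambda^{-O(1)}\le\mu\le1$, we have $10\le s\lesssim1$. Since $\Gamma\ge L^{100}$, \eqref{eq:mu} gives
\begin{equation}\label{eq:Esmall}
|E|\lessapprox L^{-(s+89)d/2}.
\end{equation}
By H\"older's inequality, \eqref{eq:BD} and \eqref{eq:mu}, every measurable $Z\subset\T^d$ satisfies
\begin{equation}\label{eq:mass}
\int_Z|f|^2\lessapprox\min\Big(|Z|^{\frac2{d+1}},\ \mu\,(|Z|/|E|)^{\frac2d}\Big).
\end{equation}
By duality, every $h$ supported in $E$ satisfies
\begin{equation}\label{eq:dual}
\|\Pi h\|_{L^2}^2\le\Gamma|E|^{2/d}\|h\|_{L^2}^2\lessapprox\mu\|h\|_{L^2}^2.
\end{equation}

\subsection{Cosets containing many points}
Let $\cQ_j$ be the set of products of $j$ distinct primes in $[L,2L]$. For $1\le j\le s$ we have $L^j\lessapprox|\cQ_j|\le L^j$. Let $G_r=r^{-1}\Z^d/\Z^d$.

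For $r\in\cQ_j$ and $t=\min(j,s-j)$, let $Z_r$ be the union of the cosets of $G_r$ containing more than $2^{-sd}L^{jd/2-td/4}$ points of $E$. By Markov's inequality,
\begin{equation}\label{eq:Zr}
|Z_r|\lesssim L^{jd/2+td/4}|E|.
\end{equation}

\begin{lem}\label{lem:spread}
For $1\le j\le s$,
$$
\frac1{|\cQ_j|}\sum_{r\in\cQ_j}\int_{E\cap Z_r}|f|^2\lessapprox L^{-1/8}\mu.
$$
\end{lem}

\begin{proof}
Let $g=\one_Ef$, $g_r=\one_{Z_r}g$ and $h_r=\Pi_rg_r$. The symbol of $\Pi_r$ is periodic modulo $r$, so $\Pi_r$ is convolution with a measure on $G_r$. It therefore commutes with multiplication by $\one_{Z_r}$. Since $\Pi_rf=f$, we get
\begin{equation}\label{eq:hr}
h_r=\one_{Z_r}\Pi_rg,\qquad\int_{E\cap Z_r}|f|^2=\langle h_r,f\rangle.
\end{equation}

The sets $E$ and $Z_r$ are unions of cubes from a grid of mesh at least $\lambda^{-O(1)}$. So $g$ and $g_r$ have $H^{1/4}$ norms at most $\lambda^{O(1)}$. Up to an $L^2$ error smaller than any prescribed power of $\lambda^{-1}$, their frequencies thus satisfy $|k|\le\lambda^{O(1)}$. For such $k$ with $Q(k)\ne m$, the integer $Q(k)-m$ has $\lessapprox1$ divisors. Hence the frequency supports of the operators $\Pi_r-\Pi$ have overlap $\lessapprox1$ in this range. In particular,
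\begin{equation}\label{eq:sieve}
\sum_{r\in\cQ_j}\|(\Pi_r-\Pi)g\|_{L^2}^2\lessapprox\mu.
\end{equation}
By \eqref{eq:dual}, $\|\Pi g\|_{L^2}$ and $\|\Pi g_r\|_{L^2}$ are $\lessapprox\mu$. By \eqref{eq:hr}, $\|(\Pi_r-\Pi)g_r\|_{L^2}\le\|\Pi_rg\|_{L^2}$. The same overlap bound therefore gives, for any nonempty $\cF\subset\cQ_j$,
\begin{equation}\label{eq:family}
\Big\|\sum_{r\in\cF}h_r\Big\|_{L^2}\lessapprox|\cF|\mu+\Big(\sum_{r\in\cF}\|(\Pi_r-\Pi)g\|_{L^2}^2\Big)^{1/2}.
\end{equation}

Partition $\cQ_j$ into $O(L^{j-t})$ families $\cF$ of size at most $L^t$. Let $Z_\cF=\bigcup_{r\in\cF}Z_r$ and $\theta=\max_\cF\int_{Z_\cF}|f|^2$. The function $\sum_{r\in\cF}h_r$ is supported in $Z_\cF$. So \eqref{eq:hr}--\eqref{eq:family} and Cauchy--Schwarz give
$$
\sum_{r\in\cQ_j}\int_{E\cap Z_r}|f|^2\lessapprox\theta^{1/2}\big(L^j\mu+(L^{j-t}\mu)^{1/2}\big)
=L^j\mu\Big(\theta^{1/2}+\Big(\frac\theta{L^{j+t}\mu}\Big)^{1/2}\Big).
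$$
By \eqref{eq:Zr}, $|Z_\cF|\lesssim L^{t+jd/2+td/4}|E|\le L^{sd/2}|E|$. The first bound in \eqref{eq:mass}, with \eqref{eq:Esmall}, gives $\theta\le L^{-1}$.

If $t=0$, then $j=s$ and $L^j\mu\ge1$, so we are done. If $t\ge1$, the second bound in \eqref{eq:mass} gives
$$
\frac\theta{L^{j+t}\mu}\lessapprox L^{-t/2+2t/d}\le L^{-1/4}.\qedhere
$$
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem~\ref{thm:main}}
We keep the assumptions of Section~\ref{sec:modulus}. If $q$ is uniform in $\cQ_s$, then a random divisor of $q$ with $j$ prime factors is uniform in $\cQ_j$. By Lemma~\ref{lem:spread}, some $q\in\cQ_s$ satisfies
$$
\int_{E'}|f|^2\ge\frac\mu2,\qquad\text{where }E'=E\setminus\bigcup_{r\mid q,\ r>1}Z_r.
$$
Identify each coset of $G_q$ with $(\Z/q\Z)^d$. This identifies $G_r$ with the subgroup $(\Z/q\Z)^d[r]$, and $\Pi_q$ with the projector of Section~\ref{sec:local}. For a divisor $r\in\cQ_j$ of $q$,
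$$
2^{-sd}L^{jd/2-td/4}\le r^{d/2}\min(r,q/r)^{-d/4}.
$$
So $E'$ meets every coset of $G_q$ in a sparse set.

Apply Theorem~\ref{thm:local} to $\one_{E'}f$ on each coset, using $|f|\lesssim\alpha$ on $E'$, and integrate over the cosets. This gives
$$
q\|\Pi_q(\one_{E'}f)\|_{L^2}^2\lessapprox L^2\alpha^2|E|\sim L^2\mu.
$$
On the other hand,
$$
\frac\mu2\le\langle\one_{E'}f,f\rangle=\langle\Pi_q(\one_{E'}f),f\rangle\le\|\Pi_q(\one_{E'}f)\|_{L^2}.
$$
Hence $L^s\mu\le q\mu\lessapprox L^2$, which contradicts \eqref{eq:s}.

We conclude that $\Gamma\lesssim_\eta\lambda^\eta$ for every $\eta>0$. The lower bound required of $d$ was absolute throughout; in particular it did not depend on $s$ or $\eta$. This proves \eqref{conjB} for $p=p^*$. Smaller $p$ follow from H\"older's inequality. Larger $p$ follow from Bernstein's inequality, since $d(\frac1{p^*}-\frac1p)=\frac{d-2}2-\frac dp$. \qed

\subsection{From Theorem~\ref{thm:main} to the corollaries}

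\begin{proof}[Proof of Corollary~\ref{cor:proj}]
The window contains $O(\lambda\delta)$ eigenvalues. For $p\ge p^*$, Theorem~\ref{thm:main} and Cauchy--Schwarz give
$$
\|P_{\lambda,\delta}\|_{L^2\to L^p}\lesssim\lambda^{\frac{d-2}2-\frac dp+\epsilon}(\lambda\delta)^{1/2}=\lambda^{\sigma(p)/2+\epsilon}\delta^{1/2}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:res}]
Let $z=(x+iy)^2$, so that $|z|\le2x^2$ and $|\operatorname{Im}z|\ge2$. By Theorem~\ref{thm:main} and duality, the projector onto an eigenvalue $m\le4x^2$ has norm $\lesssim x^\epsilon$ from $L^{(p^*)'}$ to $L^{p^*}$. The eigenvalues lie in a fixed arithmetic progression, so $\sum_{m\le4x^2}|z-m|^{-1}\lesssim\log(2+x)$.

On the remaining frequencies the symbol of the resolvent is $O((1+|k|^2)^{-1})$. That part maps $H^{-1}$ to $H^1$, and hence $L^{(p^*)'}$ to $L^{p^*}$ by Sobolev embedding.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
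Let $f(x)=\sum_{k\in A}e^{2\pi ik^Tx}$. The number of solutions is
$$
\|f\|_{L^4}^4\le\|f\|_{L^\infty}^{4-p^*}\|f\|_{L^{p^*}}^{p^*}\lesssim\lambda^\epsilon|A|^{4-p^*/2}=\lambda^\epsilon|A|^{3-\frac2{d-2}}.\qedhere
$$
\end{proof}

\end{document}
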